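# Double condensation of an interacting spin-1 Bose gas with fixed magnetization in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an interacting spin-1 Bose gas with fixed magnetization condenses in two steps. We treat the quantum gas on a cubic lattice, including spin-changing collisions and the quadratic Zeeman shift. The coupling is weak but independent of the volume, and the temperature may lie anywhere inside the phases considered. Between the two critical temperatures exactly one Zeeman component has long-range order, and the other two have exponentially decaying correlations. Below the second critical temperature we find the weak-coupling limit of each condensate fraction. A ferromagnetic gas in a fixed field has the ideal-gas fractions. In a weak field the interaction changes them by a finite amount: all three components of a magnetized ferromagnetic gas condense, and an antiferromagnetic gas condenses in $m_F=\pm1$.

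## I. Introduction

Collisions in a spinor Bose gas transfer atoms between Zeeman components while conserving the atom number and the magnetization [1]. With two conserved quantities, the components need not condense at the same temperature.

Isoshima, Ohmi and Machida predicted such a double condensation [2]. Lang and Witkowska included the quadratic Zeeman effect, solved the ideal gas, and simulated the interacting gas with classical fields in boxes smaller than the spin healing length [3]. Hartree–Fock–Popov and Hartree–Fock phase diagrams were computed in Refs. [4,5], and Frapolli et al. observed stepwise condensation in sodium [6]. All these treatments of the interacting gas rest on approximations whose error is not controlled.

Rigorous results at positive temperature cover the scalar gas in the Gross–Pitaevskii limit [7] and hard-core lattice bosons at half filling [8]. Recent preprints by OpenAI prove condensation of the dilute scalar gas in the thermodynamic limit [9]. They give a positive condensate fraction at very low temperature, and do not locate the transition. We know of no such theorem for a gas with spin-changing collisions.

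In this paper we prove the double condensation for the quantum Gibbs state in the thermodynamic limit. We also determine the condensate fractions and the critical temperatures to leading order in the coupling.

Long-range order is obtained by averaging over random routes that rarely meet and estimating a second moment. This idea comes from Refs. [10,11] and was applied to bosons in Ref. [9]. There, particles are displaced within a short interval of imaginary time. Here we reconnect pieces of world lines that wind many times around the time circle, which keeps the method accurate up to the critical temperatures. A local comparison between Gibbs states controls each Zeeman component separately.

## II. The model

We regularize the contact interaction on the torus $(\mathbb Z/L\mathbb Z)^3$ of volume $V=L^3$, and set the hopping amplitude and $k_B$ equal to one. The Hamiltonian is

$$
H=\sum_{j=+,0,-}\sum_x a_j^\dagger(x)(-\Delta-\mu_j)a_j(x)+\frac U2\sum_x :\!n(x)^2+\gamma\,\mathbf F(x)^2\!:\,. \tag{1}
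$$

Here $n=\sum_jn_j$ is the density, $\mathbf F=a^\dagger\mathbf f a$ is the spin density, and

$$
\mu_0=\mu,\qquad \mu_\pm=\mu\pm\eta-q .
$$

The usual couplings are $c_0=U>0$ and $c_2=\gamma U$. We fix $0<|\gamma|<1$. The gas is ferromagnetic for $\gamma<0$ and antiferromagnetic for $\gamma>0$. The interaction on one site equals

$$
\tfrac12\sum_{j,k}g_{jk}:\!n_jn_k\!:+\,\gamma U\big(a_0^{\dagger2}a_+a_-+\text{h.c.}\big), \tag{2}
$$

with $g_{++}=g_{--}=g_{\pm0}=(1+\gamma)U$, $g_{00}=U$ and $g_{+-}=(1-\gamma)U$. It lies between $cUn^2-CU$ and $CUn^2$. Throughout, $c$ and $C$ are positive constants independent of $U$ and $L$.

We use the grand canonical state at temperature $T=1/\beta$, as Ref. [3] does for the ideal gas. The multipliers $\mu$ and $\eta$ fix the mean density $\bar n$ and the mean magnetization density $\bar m$, with $0\le\bar m<\bar n$. Strict convexity of the pressure determines them uniquely, and $\eta\ge0$.

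The condensate densities are

$$
n_j^c=V^{-2}\sum_{x,y}G_j(x,y),\qquad G_j(x,y)=\langle a_j^\dagger(x)a_j(y)\rangle .
$$

We write $n_j^c\to\rho_j$ to mean

$$
\lim_{U\to0}\ \sup_{L\ge U^{-2}}|n_j^c-\rho_j|=0 . \tag{3}
$$

If $\rho_j>0$, this implies condensation as $L\to\infty$ at every sufficiently small fixed $U$. The healing length is of order $\xi=U^{-1/2}$.

## III. The ideal gas

We recall the solution of Ref. [3], with the lattice dispersion $\epsilon_k=\sum_{\alpha}2(1-\cos k_\alpha)$. Let

$$
n^T(\mu)=\int\frac{d^3k}{(2\pi)^3}\frac1{e^{\beta(\epsilon_k-\mu)}-1},\qquad n_*=n^T(0).
$$

The chemical potentials and the condensate densities $\rho_j$ solve

$$
\bar n=\sum_j\big[n^T(\mu_j)+\rho_j\big],\qquad \bar m=\sum_j j\big[n^T(\mu_j)+\rho_j\big], \tag{4}
$$

with $\mu_j\le0$, $\rho_j\ge0$ and $\mu_j\rho_j=0$. These are the optimality conditions of a strictly convex problem in $(\mu,\eta)$. For $q>0$ the solution is unique, and there are four open phases:

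- **A:** all $\mu_j<0$.
- **B:** $\rho_+>0$ and $\mu_0<0$.
- **B′:** $\rho_0>0$ and $\mu_+<0$.
- **C:** $\rho_+>0$ and $\rho_0>0$.

In phase C,

$$
\rho_+=\bar m-n_*+n^T(-2q),\qquad \rho_0=\bar n-\bar m-n_*-2n^T(-2q). \tag{5}
$$

Both decrease with $T$, and the first of them to vanish defines $T_{c2}$. Phase B or B′ lies just above $T_{c2}$, except at the threshold magnetization where they vanish together.

For $q=0$, the temperature $T_{c2}$ is given by $3n_*=\bar n-\bar m$, and phases A and B lie above it. Below it, Eq. (4) fixes only

$$
\rho_++\rho_0+\rho_-=n_c\equiv\bar n-3n_*,\qquad \rho_+-\rho_-=\bar m<n_c . \tag{6}
$$

## IV. The interacting gas

### A. Phase diagram and condensate fractions

**Theorem 1 (fixed field).** *Fix $q>0$.*

*(a) In phases A, B and B′ for either sign of $\gamma$, and in phase C for $\gamma<0$, every $n_j^c$ tends to its ideal-gas value $\rho_j$.*

*(b) In phases A, B and B′ there is $\alpha>0$ such that, for small $U$, every component with $\rho_j=0$ satisfies*

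$$
0\le G_j(x,y)\le C_U\,e^{-\alpha|x-y|}\qquad\text{for all }L\ge U^{-2}.
$$

**Theorem 2 (weak field).** *Let $q=U\hat q$ with $\hat q\ge0$ fixed. In phases A and B of the ideal gas with $q=0$, both statements of Theorem 1 hold. Below $T_{c2}$ the following hold.*

*(a) If $\gamma<0$ and $\hat q>0$, then $n_j^c\to\rho_j$, where $\rho$ is the unique minimizer of*

$$
\frac{|\gamma|}2\big(\rho_0-2\sqrt{\rho_+\rho_-}\big)^2+\hat q\,(\rho_++\rho_-) \tag{7}
$$

*over nonnegative densities obeying (6). For $\bar m>0$ all three $\rho_j$ are positive.*

*(b) If $\gamma>0$, $\bar m>0$ and $\hat q<\sqrt{n_c^2+\gamma\bar m^2}-n_c$, then*

$$
n_\pm^c\to\tfrac12(n_c\pm\bar m),\qquad n_0^c\to0 .
$$

For example, take $\gamma<0$, $q>0$ and a nonzero magnetization other than the threshold value. By Theorem 1, one and the same weakly interacting gas has no condensate at high temperature, exactly one at intermediate temperature, and at least two at low temperature. The proofs allow $T$ to converge along with $U$, so the statements are uniform on compact subsets of each phase. In this sense both critical temperatures tend to their ideal values.

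The energy (7) is the familiar mean-field energy [12], and the field in Theorem 2(b) is a mean-field threshold for phase separation [13]. The theorems show that these expressions, taken at the thermally depleted density $n_c$, are exact at weak coupling in infinite volume.

It suffices to study sequences with $U\to0$ and $L\ge U^{-2}$ along which

$$
\mu_j\le CU,\qquad \mu_j\to\bar\mu_j\in[-\infty,0],\qquad \mu_j/U\to\nu_j\in[-\infty,\infty). \tag{8}
$$

The symbol $o(1)$ refers to such a sequence. We call the component $j$ *active* if $\nu_j$ is finite. For spinors $\phi\in\mathbb C^3$ supported on the active components, define

$$
\mathcal G(\phi)=\frac12|\phi|^4+\frac\gamma2|\phi^\dagger\mathbf f\phi|^2-\sum_{j\text{ active}}\Big[\nu_j-\sum_k(1+\delta_{jk})\frac{g_{jk}}U\,n^T(\bar\mu_k)\Big]|\phi_j|^2 .
$$

**Proposition.** *Assume (8). If all minimizers of $\mathcal G$ have the same value $|\phi_j|^2=\rho$, then $n_j^c$ tends to $\rho$ along the sequence.*

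We prove this in Secs. IV B–E. Appendix A deduces the condensate fractions from it, and Sec. IV F proves the exponential decay.

### B. Local structure of the Gibbs state

For a box $B$, let $b_B=|B|^{-1}\sum_{x\in B}a_j(x)$.

**Lemma 1.** *Assume (8). Along a subsequence there is a random minimizer $\phi$ of $\mathcal G$ such that, for every component $k$,*

$$
\langle n_k(x)\rangle\to n^T(\bar\mu_k)+\mathbb E|\phi_k|^2 . \tag{9}
$$

*Suppose that all minimizers have $|\phi_j|^2=\rho$. Let $B,B'$ be boxes with sides between $\ell$ and $C\ell$, at distance at most $C\ell$, where $\ell\to\infty$. Then*

$$
\langle b_B^\dagger b_B\rangle\le\rho+o(1),\qquad
\langle b_{B'}^{\dagger2}b_B^2\rangle\le\rho^2+o(1),\qquad
\langle b_{B'}^\dagger b_B\rangle\ge\rho-C\ell/\xi-o(1). \tag{10}
$$

*Proof.* Write $H=H_{\rm ref}+U\sum_xw(x)$. Here $H_{\rm ref}$ is the ideal gas with chemical potentials $\mu_k^{\rm ref}=-U^2$ for active $k$, and $\mu_k^{\rm ref}=\mu_k$ otherwise. Let $\mathcal S$ be the relative entropy of the Gibbs state of $H$ with respect to that of $H_{\rm ref}$.

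As a trial state, displace the reference state by a constant spinor $\phi$. By Wick's theorem the mean of $w$ then tends to $w_0+\mathcal G(\phi)$, with a constant $w_0$. The variational principle gives

$$
T\mathcal S/V+U\langle w\rangle\le U\big(w_0+\min\mathcal G+o(1)\big). \tag{11}
$$

Hence $\mathcal S\le CUV$ and $\langle n(x)^2\rangle\le C$.

Let $\psi(x)\in\mathbb C^3$ be the random field given by the Husimi distribution of the Gibbs state. For the reference state this field is a Gaussian $\zeta$, with density proportional to $e^{-(\zeta,\mathcal M\zeta)}$ and $\mathcal M=1-e^{-\beta(-\Delta-\mu^{\rm ref})}$. A measurement cannot increase relative entropy. Talagrand's inequality [14] therefore gives a coupling $\psi=\zeta+\Phi$ with $\mathbb E(\Phi,\mathcal M\Phi)\le\mathcal S$. We average the coupling over translations. Since $\mathcal M\ge c(-\Delta+\min\{|\mu^{\rm ref}|,1\})$,

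$$
\mathbb E|\Phi(x)-\Phi(y)|^2\le CU|x-y|^2, \tag{12}
$$

and $\mathbb E|\Phi_k(x)|^2\to0$ for inactive $k$.

Pass to a limit of the finite-dimensional distributions. The field $\Phi$ becomes a random constant $\phi$. Because $U^2V\to\infty$, the limit of $\zeta$ has an absolutely continuous spectrum and is ergodic. By the ergodic theorem it is independent of the translation-invariant variable $\phi$.

We have $\langle w\rangle=\mathbb E\,W(\psi(0))$, where the antinormal symbol $W$ satisfies $W\ge c|\psi|^4-C$. Fatou's lemma gives $\liminf\langle w\rangle\ge w_0+\mathbb E\,\mathcal G(\phi)$. Comparison with (11) shows that $\phi$ is almost surely a minimizer and that $|\psi(0)|^4$ is uniformly integrable. This proves (9).

Finally, the box average of $\zeta_j$ tends to zero in $L^4$. The box average of $\Phi_j$ has $L^4$ norm at most $\|\Phi_j(0)\|_4$, which tends to $\sqrt\rho$. Reordering the operators $b,b^\dagger$ produces errors $O(\ell^{-3})$. These facts and (12) give (10). ∎

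The zero-momentum mode is an average of translates of $b_B$. Thus $n_j^c\le\langle b_B^\dagger b_B\rangle\le\rho+o(1)$. Only the lower bound in the Proposition remains, and we may assume $\rho>0$. In particular, $j$ is active.

### C. Comparison of Gibbs states

Let $H_0$ be the ideal gas with chemical potentials $\min\{\mu_k,-U\}$. A family of self-adjoint on-site polynomials $w(x)$ is *admissible* if

$$
c\,n(x)^2-C\le w(x)\le C\big(n(x)^2+1\big)
$$

with fixed constants. We write $\langle\cdot\rangle_w$ for the Gibbs state of $H_0+U\sum_xw(x)$. The Hamiltonian (1) has this form.

**Lemma 2.** *Let $w$ be admissible.*

*(a) If $A$ is a union of boxes with sides at least $\xi$, then $\sum_{x\in A}\langle n(x)^2\rangle_w\le C|A|$.*

*(b) Let $w'$ be admissible and conserve the atom number. If $Q$ is a box with sides $K\xi+O(1)$ and $K\ge1$, then*

$$
\sum_{x\in Q}\Big(\langle w(x)-w'(x)\rangle_w-\langle w(x)-w'(x)\rangle_{w'}\Big)\le C|Q|/K,
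$$

*with $C$ independent of $K$.*

*Proof.* We use a form of Fock-space localization [15]. Take independent copies $a,a'$ of the gas in the states $w,w'$, where $w'=0$ is also allowed. For a set $A$, let $\partial A$ consist of the outside sites within distance $\xi$. Rotate the two copies into each other:

$$
a\mapsto a\cos\theta+a'\sin\theta,\qquad a'\mapsto a'\cos\theta-a\sin\theta .
$$

Choose $\theta(x)=\pi/2$ within distance 1 of $A$, $\theta(x)=0$ beyond distance $\xi-1$, and $|\nabla\theta|\le C/\xi$.

The rotation is unitary, so it cannot lower the energy of the product Gibbs state. It exchanges the copies in $A$. On each bond it multiplies the mean hopping energy by $\cos(\theta(x)-\theta(y))$, the mixed terms vanishing because $\langle a'\rangle=0$. It also preserves $n(x)+n'(x)$. Since $\xi^{-2}=U$, we obtain

$$
\sum_{A}\big(\langle w-w'\rangle_w-\langle w-w'\rangle_{w'}\big)\le C\sum_{\partial A}\big(1+\langle n^2\rangle_w+\langle n^2\rangle_{w'}\big). \tag{13}
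$$

Take $w'=0$, for which $\langle n^2\rangle_{w'}\le C$. Let $M_r$ be the sum of $\langle n^2\rangle_w$ within distance $r\xi$ of a given site. Equation (13) gives $M_r\le Cr^3\xi^3+C(M_{r+1}-M_r)$. Thus $M_r\le\lambda M_{r+1}+Cr^3\xi^3$ with $\lambda<1$. The torus is finite, so iteration gives $M_1\le C\xi^3$. This proves (a). Inserting (a) into (13) proves (b). ∎

Let $Z=\operatorname{Tr}e^{-\beta H}$, and take $A$ as in (a). Suppose that $\pm v(x)\le\varepsilon(1+n(x)^2)$, with $\varepsilon$ at most a small constant $\varepsilon_0$. Convexity of the logarithm of the partition function and (a) give

$$
\operatorname{Tr}e^{-\beta(H-U\sum_{x\in A}v(x))}\le Z\,e^{C\varepsilon U|A|}. \tag{14}
$$

### D. World lines and connectors

Replacing $a_0$ by $ia_0$ if necessary, we make the last coefficient in (2) negative. The Dyson and Feynman–Kac expansions [16] then express traces as integrals over diagrams with nonnegative weights. A diagram $\omega$ lives on the time circle of length $\beta$ and contains:

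- spin-changing *vertices*, each with weight $|\gamma|U\,dt$;
- *lines*, which join a creation operator to an annihilation operator of the same spin, at vertices or at inserted operators;
- closed *loops* without vertices.

Lines and loops are continuous-time random walks and may last for many periods $\beta$. A walk of spin $k$ and duration $s$ carries the factor $e^{\mu_ks}$. The whole diagram carries $e^{-\mathcal V(\omega)}$, where $\mathcal V\ge0$ is the time integral of the first term of (2), summed over sites. We denote the mutual repulsion of a path $\sigma$ and a diagram by $\mathcal V(\sigma,\omega)\ge0$.

The Markov property gives the following *cutting rule*. Select disjoint stretches in the interior of lines or loops and delete them. What remains is a diagram with field operators inserted at the cuts. The original weight is the weight of this remainder, times the free weights of the stretches, times the exponential of minus the repulsion they add. The rule can also be read backwards, to glue stretches in.

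We divide all weights by $Z$. The diagrams of $Z$ form the *closed ensemble*, which is a probability measure. Those of $\operatorname{Tr}e^{-\beta H}b_{B'}^\dagger b_B$ form an *open ensemble*, whose mass is the average of $G_j$ over the two boxes.

**Cells and tame paths.** Fix a small $\delta>0$ and put

$$
\ell=\lfloor\delta^2\xi\rfloor,\qquad p=\ell^{-2}.
$$

Partition the torus into a grid of *cells* $B_i$ with sides $\ell$ or $\ell+1$. Let $\hat B_i$ be the union of the cells within grid distance 15 of $B_i$.

A spin-$j$ path $\sigma$ between two points at time zero is *tame* if it lasts between $\ell^2$ and $2\ell^2$ periods and satisfies

$$
\operatorname{diam}\sigma\le C_0\ell,\qquad \int_0^\beta\sum_xn_\sigma(x,t)^2\,dt\le C_0\ell^2 .
$$

Here $n_\sigma$ is the occupation number of $\sigma$. For a free walk, the means of these two quantities are $O(\ell)$ and $O(\ell^2)$; the second bound uses $\sum_re^{r\beta\Delta}(0,0)\le C$, with the sum over $r\le2\ell^2$.

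Take $u\in B_i$ and $v\in\hat B_i$. By the local limit theorem, either half of a bridge from $u$ to $v$ of such a duration has bounded density with respect to the free walk. For large $C_0$, at least half of these bridges are therefore tame, and the tame ones have total random-walk mass at least $c/\ell$. Let $P_{uv}$ be their normalized law.

By the Cauchy–Schwarz inequality, the self-repulsion of a tame path and the mutual repulsion of two tame paths are at most $CU\ell^2\le C\delta^4$.

**Labels.** Mark each passage of a spin-$j$ line or loop through time zero independently with probability $p$. The two ends of an open diagram also count as marks. A *segment* is a stretch between consecutive marks on one line or loop.

Include in the weight of a segment its chemical potential, its self-repulsion, and the probability that it has no interior marks. For tame segments these factors are bounded below. Hence their weight dominates $\kappa P_{uv}$, where $\kappa=c/\ell$.

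We label each tame segment from $B_i$ to $\hat B_i$ independently as a *connector of cell $i$*. The labelling probability is chosen so that connectors have weight exactly $\kappa P_{uv}$. Marks and labels do not change the measure on diagrams.

Let $h_i$ be the number of connectors of cell $i$, and set

$$
\chi_i(\omega)=\sup_{u\in B_i,\,v\in\hat B_i}\int P_{uv}(d\sigma)\,e^{\mathcal V(\sigma,\omega)} .
$$

**Lemma 3.** *Fix a constant $C_2\ge1$. In any open ensemble whose two boxes have sides at least $\ell$,*

$$
\Theta_i\equiv e^{C_2U\ell^2}\chi_i^6\Big(1+\frac{C_2}{1+h_i}\Big)\le1+C\delta+Y_i ,
$$

*where $Y_i\ge0$ and*

$$
\int\prod_{i\in\mathcal T}Y_i\le\varepsilon^{|\mathcal T|}
$$

*for every nonempty set $\mathcal T$ of cells. The constant $C$ does not depend on $\delta$. At fixed $\delta$, we have $\varepsilon=o(1)$ uniformly in $\mathcal T$ and in the two boxes.*

The proof is in Appendix B.

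The number of connectors measures the local condensate. Put $h_*=p^2\kappa|B_i||\hat B_i|$, which is of order $\ell$ and independent of $i$ up to a factor $1+o(1)$. Cut out one connector, and use $\int P_{uv}(d\sigma)e^{-\mathcal V(\sigma,\omega)}\ge1/\chi_i\ge2-\chi_i$. By Lemma 3, the closed ensemble satisfies

$$
\mathbb E\,h_i\ge h_*\big[(1-C\delta)\langle b_{\hat B_i}^\dagger b_{B_i}\rangle-o(1)\big].
$$

Cutting out two connectors and dropping their repulsion gives

$$
\mathbb E\,h_i^2\le h_*^2\langle b_{\hat B_i}^{\dagger2}b_{B_i}^2\rangle+O(\ell).
$$

The error term covers equal connectors, connectors sharing a mark, and connectors that close on themselves. With (10) we conclude that

$$
\mathbb E\,(h_i/h_*-\rho)^2\le C\delta+o(1). \tag{15}
$$

### E. Long-range order

Take two cells whose grid distance $D$ exceeds a large constant. Appendix C constructs a random route $\pi=(i_0,\dots,i_D)$ between them. At each step one fixed coordinate advances by one, and the others change by at most 15.

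For two independent routes $\pi,\pi'$, let $S$ be the set of $t$ for which $i_t$ and $i_t'$ are within a given constant distance. We choose this constant so that connectors belonging to the two routes can repel each other only at steps in $S$. For small $s>0$,

$$
\mathbb E\,(1+s)^{|S|}\le1+Cs,\qquad\text{uniformly in }D. \tag{16}
$$

**A change of variables.** Call the starting points of the connectors of cell $i$ its *outlets*, and their end points its *inlets*. A *joint* of type $(i,i')$ is a mark that is an inlet of $i$ and an outlet of $i'$. It lies in $B_{i'}$.

A labelled diagram is determined by three sets of data.

1. The remainder after all connectors and joints are deleted, with a record of the cell to which each of its inlets belongs.
2. The joints. Having $J$ joints of type $(i,i')$ carries weight $(p|B_{i'}|)^J/J!$, and their positions are independent and uniform.
3. For each cell, a bijection from its $h_i$ outlets to its $h_i$ inlets, together with the connecting paths. These data have total weight $\kappa^{h_i}h_i!$. The bijection is uniform, and the paths are independent with laws $P_{uv}$.

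The weight is the product of these weights and $e^{-\mathcal W}$. Here $\mathcal W$ is the repulsion of the connectors with each other and with the remainder.

An outlet $u$ and an inlet $v$ of one cell can be removed by *contraction*. If they are joined, delete their connector. Otherwise delete both of their connectors, and join the two partners by a fresh path with law $P$. Contraction takes a uniform bijection to a uniform bijection.

Let $\nu_+$ be the open ensemble, restricted so that the open line starts at a uniform point $z_0\in B_{i_0}$ with a connector of $i_0$, and the line ending at a uniform point $z_{D+1}\in B_{i_D}$ ends with a connector of $i_D$. Thus $z_0$ is an extra outlet and $z_{D+1}$ an extra inlet. Define $\nu_-$ by exchanging $i_0$ and $i_D$. Cutting off the two terminal connectors bounds the masses:

$$
|\nu_\pm|\le(1+o(1))\,\kappa h_*\,\bar G_\pm . \tag{17}
$$

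Here $\bar G_+$ is the average of $G_j$ over $\hat B_{i_0}\times B_{i_D}$, and $\bar G_-$ its average over $\hat B_{i_D}\times B_{i_0}$.

**First moment.** Given a diagram $\omega$ of $\nu_+$, choose joints $z_t$ of type $(i_{t-1},i_t)$ for $1\le t\le D$. In each cell $i_t$, contract the outlet $z_t$ with the inlet $z_{t+1}$. This produces a closed diagram $\omega_1$. Define

$$
f_\pi(\omega)=\sqrt{h_{i_0}h_{i_D}}\sum_{z_1,\dots,z_D}\ \prod_{t=1}^D\frac1{p|B_{i_t}|}\ \prod_{t=0}^D\frac1{\kappa h_{i_t}}\ \mathbb E_{\rm fresh}\,e^{\mathcal W(\omega)-\mathcal W(\omega_1)} ,
$$

where the last mean is over the fresh paths. Each factor converts a weight of $\omega$ into the corresponding weight of $\omega_1$. Therefore

$$
\int f_\pi\,d\nu_+=\mathbb E\sqrt{(h_{i_0}+1)(h_{i_D}+1)}\ \ge\ h_*\big(\rho-C\sqrt\delta-o(1)\big). \tag{18}
$$

The mean is in the closed ensemble, and the inequality follows from (15).

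**Second moment.** We claim that

$$
\int f_\pi f_{\pi'}\,d\nu_+\le\kappa^{-2}\int\prod_{t\in S}\Theta_{i_t}\,d\nu_- \tag{19}
$$

for a suitable constant $C_2$.

The left side sums over two choices of joints, $z$ and $z'$. They produce closed diagrams $\omega_1,\omega_2$ and the factor $e^{\mathcal W(\omega)-\mathcal W(\omega_1)-\mathcal W(\omega_2)}$. Let $I=\{t:z_t=z_t'\}$, which always contains $0$ and $D+1$.

Construct a diagram $\omega''$ as follows. Remove all $z_t$ and $z'_t$. For each $t\in I$ with $1\le t\le D$, add a uniformly placed joint of the reversed type $(i_t,i_{t-1})$. Also add a uniformly placed extra inlet in cell $i_0$ and an extra outlet in cell $i_D$.

In a cell shared by the routes, the numbers of inlets and outlets both change from $h$ to

$$
h''=h-2+d,\qquad d=\mathbf 1_{t\in I}+\mathbf 1_{t+1\in I}.
$$

Hence $\omega''$ is a diagram of $\nu_-$.

We still have to specify its connectors. In a cell on one route only, use the contraction already made for $\omega_1$ or $\omega_2$. In a shared cell, let each added inlet or outlet take the place of a removed one, and contract the other removed points in pairs. Draw afresh the at most two connectors that have changed. Before the repulsion is included, the bijections of $\omega''$ are again uniform, and its paths are independent.

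*The weights without repulsion.* Cells on one route only, and joints with $t\notin I$, give exactly the weights of $\omega''$. Relative to those weights, a shared cell gives

$$
\frac{\kappa^hh!}{(\kappa h)^2\,\kappa^{h''}h''!}\le(\kappa h)^{-d}.
$$

An index $t\in I$ with $1\le t\le D$ gives $J''/(p^2|B_{i_{t-1}}||B_{i_t}|)$, where $J''$ counts the joints of the reversed type in $\omega''$. It also takes one factor $(\kappa h)^{-1}$ from each of the two adjacent cells. We have $J''\le h_{i_{t-1}}$, $h_{i_t}\ge(1+h''_{i_t})/2$ and $p\kappa|B_i|\ge c$. So this index contributes at most $C/(1+h''_{i_t})$.

The indices $0$ and $D+1$, together with the square roots in $f_\pi f_{\pi'}$, contribute $\kappa^{-2}$. Summing over $I$ gives at most

$$
\kappa^{-2}\prod_{t\in S}\Big(1+\frac C{1+h''_{i_t}}\Big).
$$

*The repulsion.* Let $\mathcal P^-$ and $\mathcal P^+$ be the connectors deleted and created in cells that lie on $\pi$ only, and define $\mathcal P'^\pm$ in the same way for $\pi'$. In shared cells, let $\mathcal A$ be the connectors of $\omega$ attached to removed points, and $\mathcal B$ the fresh connectors of $\omega''$. Each shared cell has at most four connectors in $\mathcal A$ and two in $\mathcal B$. With $\omega^\circ$ the untouched part,

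$$
\begin{aligned}
\omega&=\omega^\circ\cup\mathcal P^-\cup\mathcal P'^-\cup\mathcal A, &\qquad \omega_1&\supset\omega^\circ\cup\mathcal P^+\cup\mathcal P'^-,\\
\omega''&=\omega^\circ\cup\mathcal P^+\cup\mathcal P'^+\cup\mathcal B, &\qquad \omega_2&\supset\omega^\circ\cup\mathcal P^-\cup\mathcal P'^+ .
\end{aligned}
$$

The repulsion is a nonnegative pair interaction. In the next inequality every term involving only one route cancels. There remain $O(|S|)$ pairs of nearby tame paths, so

$$
\mathcal W(\omega)-\mathcal W(\omega_1)-\mathcal W(\omega_2)\le-\mathcal W(\omega''\setminus\mathcal B)+\sum_{\sigma\in\mathcal A}\mathcal V(\sigma,\omega^\circ)+CU\ell^2|S| .
$$

Integrating a path of $\mathcal A$ costs at most $\chi_i(\omega^\circ)$. We restore the repulsion of each path of $\mathcal B$ by means of

$$
1\le\chi_i(\omega^\circ)\int P_{uv}(d\sigma)\,e^{-\mathcal V(\sigma,\omega^\circ)} ,
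$$

at a further total cost $e^{CU\ell^2|S|}$. Since $\chi_i(\omega^\circ)\le\chi_i(\omega'')$, this proves (19).

**Conclusion.** By Lemma 3, the integral on the right of (19) is at most

$$
(1+C\delta)^{|S|}|\nu_-|+(1+C\delta+\varepsilon)^{|S|}-(1+C\delta)^{|S|}.
$$

By (16), its average over the routes is at most $(1+C\delta)|\nu_-|+o(1)$. Apply the Cauchy–Schwarz inequality in $\nu_+$ to the average of $f_\pi$ over $\pi$. Since $\kappa h_*$ is of order one, Eqs. (17)–(19) give, for small $\delta$,

$$
\big(\rho-C\sqrt\delta\big)^2\le(1+C\delta)\,\bar G_+\bar G_-+o(1).
$$

The first bound in (10) gives $\bar G_-\le\rho+o(1)$. Therefore $\bar G_+\ge\rho-C\sqrt\delta-o(1)$, uniformly in the two cells. Averaging over pairs of cells, with $G_j\ge0$ for the negligible fraction of nearby pairs, gives the same lower bound for $n_j^c$. Letting $\delta\to0$ proves the Proposition. ∎

### F. Uncondensed components

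In phases A, B and B′, Appendix A shows that the uncondensed components satisfy $\mu_k\le-c$ for small $U$. We call them *gapped*. The free weight of a gapped line from $x$ to $y$, summed over its windings, is at most $Ce^{-3\alpha|x-y|}$ for some $\alpha>0$.

In each of these phases, a conserved charge is carried by every gapped component and by no other. It is the atom number $N$ in A, the difference $N-M$ in B, and the magnetization $M$ in B′. Consequently, in every diagram of a gapped $G_j(x,y)$, the points $x$ and $y$ are connected through gapped lines. For $x\ne y$, choose a chain of $r$ such lines that links distinct sites $x=z_0,z_1,\dots,z_r=y$. Delete these lines and drop their repulsion.

Let $X(z)$ be the sum of all normally ordered monomials of degree one to three in $U^{1/4}a_k(z)$ and $U^{1/4}a_k^\dagger(z)$. At an intermediate site, the deletion leaves either one vertex missing two lines or two vertices each missing one line. Their weights are bounded by one or two insertions of $X(z)$, multiplied by $CU^{1/2}$. Each end site needs at most one insertion.

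All terms of the Dyson series are nonnegative. The sum over remainders is therefore at most

$$
C(CU^{1/2})^{r-1}\operatorname{Tr}\Big[e^{-\beta(H-\sum_lX(z_l))}\big(1+n(x)+n(y)\big)\Big].
$$

The last factor dominates any operators left at time zero. By the Peierls–Bogoliubov inequality, it can be replaced by the term $-\sqrt U(n(x)+n(y))$ in the Hamiltonian, at the cost of a constant $C_U$.

For every $\varepsilon>0$,

$$
X(z)+\sqrt U\,n(z)\le C_\varepsilon+\varepsilon Un(z)^2 .
$$

Let $\mathcal L=\sum_l|z_l-z_{l-1}|$. The sites $z_l$ can be covered by $C(1+\mathcal L/\xi)$ cubes of side $\xi$. By (14), the trace is at most $C_UZe^{C_\varepsilon r+C\varepsilon\mathcal L}$. Choosing $C\varepsilon\le\alpha$, we find

$$
G_j(x,y)\le C_U\sum_{r\ge1}(C_\varepsilon' U^{1/2})^{r-1}\sum_{z_1,\dots,z_{r-1}}e^{-2\alpha\mathcal L}\le C_U'\,e^{-\alpha|x-y|}
$$

for small $U$. This proves the decay asserted in both theorems. ∎

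## V. Summary

We have proved double condensation for the interacting quantum spin-1 gas in the thermodynamic limit and found its condensate fractions at weak coupling. The intermediate phase has exactly one condensate. Below the second critical temperature, a ferromagnetic gas in a fixed field has the ideal-gas fractions. In a weak field the fractions depend on the sign of the spin-dependent interaction.

The results concern the lattice gas with fixed mean atom number and magnetization, and we give no numerical threshold for $U$. Below $T_{c2}$, a component with $\rho_j=0$ may still carry a condensate that vanishes as $U\to0$. We do not treat the regimes below $T_{c2}$ in which the minimizers of $\mathcal G$ can have different populations. These are the ferromagnetic gas at exactly zero field, and the antiferromagnetic gas outside the range of Theorem 2(b), including phase C, where phase separation is expected.

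## Appendix A: Equations for the condensate fractions

We first check that $s=\max_k\mu_k\le CU$. Suppose $s>0$. Compare with the ideal gas at chemical potentials $\mu_k-s-U$, whose grand potential per site is $\Omega_0$. The grand potential per site of $H$ is at least $\Omega_0-(s+U)\bar n-CU$. Displacing the ideal state in the component with $\mu_k=s$, with $|\phi|^2=\bar n+1$, gives the upper bound $\Omega_0-s(\bar n+1)+CU$. Hence $s\le CU$, and every sequence has a subsequence satisfying (8).

By (9), the limits $\bar\mu_k$ and $\rho_k=\mathbb E|\phi_k|^2$ solve (4). The $\bar\mu_k$ are finite, since $\bar\mu_-=-\infty$ would force $\bar\mu_0=-\infty$ and $\bar m=\bar n$. So they are the ideal-gas chemical potentials. It remains to show that all minimizers of $\mathcal G$ have the same populations.

**Phases A, B, B′ and C.** In A, B and B′, at most one component is active, and $\mathcal G$ is strictly convex in its population. In C, the components $+$ and $0$ are active. Then $\mathcal G$ is a quadratic function of their populations, with Hessian

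$$
\begin{pmatrix}1+\gamma&1+\gamma\\1+\gamma&1\end{pmatrix}.
$$

This matrix is positive definite for $-1<\gamma<0$. The Proposition now gives Theorem 1(a) and the corresponding statement of Theorem 2.

**Weak field below $T_{c2}$.** Since $n_c>\bar m$, the component $0$ or $-$ is active. The relations $\mu_++\mu_-=2\mu_0-2q$, $\mu_+\ge\mu_-$ and $\mu_k\le CU$ then make all three active. The thermal shift in $\mathcal G$ is $(4+2\gamma)n_*$ for each component.

From now on, $\rho_k=|\phi_k|^2$ denotes the populations of a spinor. Put $s=\sum_k\rho_k$ and $m=\rho_+-\rho_-$. For some constants $\nu$ and $\hat\eta$,

$$
\mathcal G=\tfrac12s^2+\tfrac\gamma2|\phi^\dagger\mathbf f\phi|^2+\hat q(\rho_++\rho_-)-\nu s-\hat\eta m .
$$

*Ferromagnetic case.* Use $|\phi^\dagger\mathbf f\phi|^2=s^2-|\phi_0^2-2\phi_+\phi_-|^2$ and minimize over the phases. The quartic part becomes

$$
\tfrac12(1+\gamma)s^2+\tfrac12|\gamma|u^2,\qquad u=\rho_0-2\sqrt{\rho_+\rho_-}.
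$$

Replacing $u$ by $\max\{u,0\}$ gives a convex function of the populations. If $u<0$, converting a few $(+,-)$ pairs into spin-0 atoms lowers both functions, because $\hat q>0$. The two functions therefore have the same minimizers, which form a convex set with $u\ge0$.

Along a segment of minimizers, $s$ and $u$ are constant by strict convexity of the square. So $s-u=(\sqrt{\rho_+}+\sqrt{\rho_-})^2$ is constant too. Strict concavity of the square root then forces the segment to be a point.

This unique minimizer obeys (6), and hence is the unique minimizer of (7) under these constraints. Let $\bar m>0$. The derivative of (7) along the constraints is $-\infty$ at $\rho_-=0$, so $\rho_->0$. Then $u\ge0$ gives $\rho_0>0$. This proves Theorem 2(a).

*Antiferromagnetic case.* Let $\lambda=(\rho_++\rho_-)/s$. For $\lambda>0$,

$$
|\phi^\dagger\mathbf f\phi|^2\ge m^2+2\rho_0(\sqrt{\rho_+}-\sqrt{\rho_-})^2\ge m^2/\lambda ,
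$$

and the last inequality is strict if $m\neq0$ and $\lambda<1$. Therefore

$$
\mathcal G\ge\lambda\,\mathcal G_\pm(s,m/\lambda)+(1-\lambda)\,\mathcal G_0(s).
$$

Here $\mathcal G_0(s)=\frac12s^2-\nu s$ is the value for a pure $m_F=0$ spinor, and

$$
\mathcal G_\pm(s,m)=\tfrac12(s^2+\gamma m^2)-(\nu-\hat q)s-\hat\eta m,\qquad |m|\le s,
$$

is the value for a spinor with $\phi_0=0$. The function $\mathcal G_\pm$ has a unique minimizer $(s_1,m_1)$. It satisfies $s_1\ge\nu-\hat q$, and the minimum is $-\frac12(s_1^2+\gamma m_1^2)$.

Because $\bar m>0$, some minimizer of $\mathcal G$ has $m>0$. It must have $\lambda=1$ and $(s,m)=(s_1,m_1)$. The only other candidate is the pure $m_F=0$ spinor with $s=\nu$.

If that spinor were also a minimizer, then $\nu^2=s_1^2+\gamma m_1^2$, and $(n_c,\bar m)$ would be a convex combination of $(s_1,m_1)$ and $(\nu,0)$. This would give

$$
\sqrt{n_c^2+\gamma\bar m^2}\le\nu\le n_c+\hat q ,
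$$

contrary to the hypothesis. Theorem 2(b) follows.

## Appendix B: How to obtain Lemma 3

Partition the torus a second time, into *blocks* $Q$ with sides $K\xi+O(1)$. The constant $K\ge10$ is fixed below, before $\delta$. Let $Q^*$ be the union of $Q$ and its 26 neighbors. Blocks are *separated* if their sets $Q^*$ are disjoint. Assign to each cell a block that it meets, and put $k=\lfloor\xi^{3/2}\rfloor$.

By Lemma 2(a) and the Cauchy–Schwarz inequality, $|\langle b_{B'}^\dagger b_B\rangle_w|\le C_\delta$ for every admissible $w$. Bounds on perturbed partition functions, such as (14), therefore hold in open ensembles with one extra factor $C_\delta$.

### 1. Regular blocks

A block $Q$ is *regular* if the following five conditions hold.

1. The quantity $X_Q^2=|Q|^{-1}\int_0^\beta\sum_{x\in Q^*}n(x,t)^2\,dt$ is at most $C_1$.
2. The spin-$j$ occupation of $Q$, integrated over time, is at least $\beta|Q|(n_*+\rho/4)$.
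3. Spin-$j$ loops of at most $k$ periods contribute at most $\beta|Q|(n_*+\rho/8)$ to that occupation.
4. There are at most $\xi^{5/4}$ vertices in $Q^*$.
5. There is no *fast stretch* in $Q^*$. This means a spin-$j$ stretch that begins and ends with a jump, lasts at most $k+1$ periods, and has end points at distance at least $\xi$.

For each condition, we show that it fails in all of $r$ given separated blocks with weight at most $C_\delta\,o(1)^r$.

*Condition 1.* Equation (14) gives

$$
\int\prod_Qe^{\varepsilon_0U|Q|X_Q^2}\le C_\delta\prod_Qe^{CU|Q|},
$$

and $U|Q|\ge\xi$. Take $C_1$ large. Then, for every fixed $C'$,

$$
\int\prod_Qe^{C'\xi^{1/2}X_Q}\,\mathbf 1(X_Q^2>C_1)\le C_\delta\,e^{-c\xi r}. \tag{B1}
$$

*Condition 2.* Let $w'$ describe the homogeneous gas with $\mu_j$ lowered by $2sU$. As $s\to0$, the minimizers of its function $\mathcal G$ approach those of the original one. By Lemma 1, we can fix $s>0$ so that its spin-$j$ density is eventually at least $n_*+3\rho/4$.

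Now add $s'Un_j(x)$ to $H$ on the $r$ blocks, with $0\le s'\le s$. By Lemma 2(b), the mean spin-$j$ density in each block is at least $n_*+3\rho/4-C/(sK)$. We fix $K$ so that this is at least $n_*+\rho/2$. Integration over $s'$ gives

$$
\int\prod_Q\exp\Big(-sU\int_0^\beta\sum_{x\in Q}n_j\,dt\Big)\le C_\delta\prod_Qe^{-s\beta U|Q|(n_*+\rho/2)}.
$$

Markov's inequality bounds the weight of failure by $C_\delta e^{-c\xi r}$.

*Condition 3.* Deleting short loops and dropping their repulsion bounds their exponential moments by those of the free Poisson process of loops. Since $Uk\to0$, that process has density at most $n_*+o(1)$. Each loop contributes at most $\beta k$ to the occupation. The Chernoff bound gives the weight $C_\delta e^{-cr\xi^3/k}$.

*Condition 4.* Multiply the vertex weight in the sets $Q^*$ by a constant slightly larger than one, and apply (14). The weight of failure is at most $C_\delta e^{r(C\xi-c\xi^{5/4})}$.

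*Condition 5.* Cut out one fast stretch from each $Q^*$, including its first and last jumps. The heat-kernel bound makes the free weight of each at most $e^{-c\xi^2/k}$.

Each cut leaves one creation and one annihilation operator, summed over $Q^*$ and integrated over time. These terms occur, with a factor $\xi^{-6r}$, in the Dyson series for the perturbation $-\xi^{-3}\sum_x(a_j+a_j^\dagger)$ on the sets $Q^*$. Equation (14) with $\varepsilon=C/\xi$ bounds that series by $C_\delta C^r$. The weight of failure is thus at most $C_\delta(C\xi^6e^{-c\xi^{1/2}})^r$.

### 2. The factor $\chi_i$

For small $\delta$, all tame paths starting in a cell assigned to $Q$ stay in $Q^*$. We use the bound $\|e^{s\Delta}(x,\cdot)\|_2\le C(1+s)^{-3/4}$ for $s\le C\ell^2$. A free walk lasting at most $\ell^2$ periods, started at any point and time, accumulates in $Q^*$ a mean repulsion of at most

$$
CU\ell^{1/2}|Q|^{1/2}X_Q\le C\delta X_Q .
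$$

Khasminskii's lemma [17] states that a uniform bound $a<1$ on such a mean gives the bound $(1-a)^{-1}$ on the mean of its exponential. Apply it to twice the repulsion of each half of a bridge, and use $e^{x+y}-1\le\frac12(e^{2x}-1)+\frac12(e^{2y}-1)$. This gives

$$
\chi_i\le1+C\delta\qquad\text{if }X_Q^2\le C_1 . \tag{B2}
$$

Tameness and the Cauchy–Schwarz inequality give $\chi_i\le e^{C\xi^{1/2}X_Q}$ in all cases.

### 3. Regular blocks have many connectors

Call a spin-$j$ stretch *usable* for $Q$ if it starts at time zero, lasts exactly $k$ periods, and stays within $2\xi$ of $Q$. It must also lie strictly inside a line or in a loop of more than $k$ periods.

Let $Q$ be regular. By condition 5, every spin-$j$ point in $Q$ belongs to the first period of a usable stretch, with two exceptions. The point may lie on a loop of at most $k$ periods. Or it may be within $k+1$ periods of an open end or of a vertex in $Q^*$. The second exception accounts for occupation $O(k\xi^{5/4})=o(\xi^3)$. By conditions 2 and 3, there are at least $c\xi^3$ usable stretches.

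Consider $r$ cells assigned to distinct separated blocks. In the rest of this subsection, constants may depend on $\delta$. Cut out one usable stretch for each block. Each has free weight at most $Ck^{-3/2}$ for given end points $u,v$. Let $\tilde h_i\le h_i$ count the connectors of cell $i$ that lie inside the remainder, away from the cuts. Then

$$
\int\prod_i\frac{\mathbf 1(Q\text{ regular})}{1+h_i}\le\big(C\xi^{-3}k^{-3/2}\big)^r\,\mathcal R . \tag{B3}
$$

Here $\mathcal R$ is the integral of $\prod_i(1+\tilde h_i)^{-1}$ over remainders satisfying condition 1, summed over end points within $2\xi$ of the respective blocks.

To bound $\mathcal R$, fill each gap in a different way. Mark $u$ and $v$, and join them by $2N_0+1$ tame segments whose middle one is a connector of cell $i$. Place the intermediate marks in a chain of neighboring cells within $3\xi$ of $Q$. A fixed number $N_0$, depending on $K$ and $\delta$, suffices.

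The total weight of these fillings, before their mutual repulsion and that with the remainder, is at least

$$
p^2\kappa\,(p\kappa\ell^3)^{2N_0}\ge c\,\xi^{-5}.
$$

By (B2), Jensen's inequality and tameness, the repulsion costs only a constant factor per filling. The filled diagram has $h_i\le\tilde h_i+2N_0+3$. It arises in at most $\prod_ih_i$ ways, because each filling is determined by its middle connector. The cutting rule therefore gives

$$
(c\,\xi^{-5})^r\,\mathcal R\le C_\delta .
$$

The left side of (B3) is consequently at most $C_\delta(C\xi^2k^{-3/2})^r\le C_\delta(C'\xi^{-1/4})^r$.

### 4. Combining the estimates

By the two bounds on $\chi_i$, the inequality for $\Theta_i$ holds with

$$
Y_i=C\Big[e^{C\xi^{1/2}X_Q}\mathbf 1(X_Q^2>C_1)+\sum_{l=2}^5\mathbf 1(\text{condition }l\text{ fails})+\frac{\mathbf 1(Q\text{ regular})}{1+h_i}\Big].
$$

Color the cells with a number of colors depending only on $K$ and $\delta$, so that cells of the same color have distinct separated blocks. Expand $\prod_{i\in\mathcal T}Y_i$ and group the factors by color and by term.

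Apply Hölder's inequality to this bounded number of groups. The estimates above remain valid for any fixed power of each factor. The result is at most $C_\delta\,o(1)^{|\mathcal T|}$. For nonempty $\mathcal T$ the prefactor can be absorbed into the $o(1)$. ∎

## Appendix C: The random routes

The construction is a variant of the multiscale paths of Ref. [10]. Let the displacement between the two cells be $(D,d)$, with $d\in\mathbb Z^2$ and $|d|_\infty\le D$. At step $t$, round to the grid the point with longitudinal coordinate $t$ and transverse coordinate

$$
\frac{t\,d}D+\sum_{s=1,2,4,\dots}s^{3/4}\sum_l\xi_{s,l}\,\max\{0,1-|t/s-l|\}.
$$

The sum includes only tent functions supported in $[0,D]$. The coefficients $\xi_{s,l}$ are independent and uniform in $[-1,1]^2$. The end points are fixed, and each transverse step is at most $2+2\sum_ss^{-1/4}<15$.

Take $0=t_0<t_1<\dots<t_r<D$, and put $d_l=\min\{t_l-t_{l-1},D-t_l\}$. If $d_l\ge2$, there is a tent of scale $s\in(d_l/4,d_l/2]$ that is supported in $(t_{l-1},D)$ and is at least $1/2$ at $t_l$.

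Condition on the second route and on all other coefficients, and reveal the chosen coefficients in order. Each moves the route at $t_l$ uniformly over a square of side at least $c\,d_l^{3/4}$, without affecting it at $t_1,\dots,t_{l-1}$. Hence

$$
\mathbb P(t_1,\dots,t_r\in S)\le\prod_{l=1}^rC\,d_l^{-3/2}.
$$

Summing over $t_r,\dots,t_1$ in this order gives at most $C^r$. Therefore

$$
\mathbb E(1+s)^{|S|}\le(1+s)^2\sum_{r\ge0}(Cs)^r ,
$$

which proves (16).
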